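\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\vb}{\vec{b}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\ud}{\underline{\delta}}
\newcommand{\od}{\overline{\delta}}
\newcommand{\ur}{\underline{r}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\avg}{avg}

\title[Free boundary regularity at almost every time]{Porous Medium Equation with a Drift:\\ Free Boundary Regularity at Almost Every Time}
\author{Claude}
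\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the porous medium equation with an arbitrary smooth drift and bounded, compactly supported initial data. In dimensions two and three we prove that, at almost every time, the advancing free boundary is everywhere $C^{1,\alpha}$ and the pressure is Lipschitz and non-degenerate near it. No monotonicity, flatness or topological assumption is made. In every dimension the singular points are exactly the critical points of a semiconcave function, the arrival time along streamlines. The main difficulty is that the drift destroys the comparison principle for the Newtonian potential of the density. We recover it at the cost of one logarithm (Proposition \ref{comparison}).
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns non-negative solutions of
\begin{equation}\label{main}
\varrho_t=\Delta\varrho^m+\nabla\cdot(\varrho\,\vb)\quad\text{in }\R^d\times(0,\infty),\qquad \varrho(\cdot,0)=\varrho_0,
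\end{equation}
where $m>1$ and $d\ge2$. Our standing assumptions are
\begin{equation}\label{standing}
\begin{gathered}
\varrho_0\ge 0\text{ is bounded and compactly supported;}\\
\vb,\ \partial_t\vb\text{ and all their $x$-derivatives are continuous, and bounded on bounded time intervals.}
\end{gathered}
\end{equation}
In its positive set $\Omega$, the pressure $u=\frac{m}{m-1}\varrho^{m-1}$ satisfies
\begin{equation}\label{pressure}
u_t=(m-1)u\,\Delta u+|\nabla u|^2+\nabla u\cdot\vb+(m-1)u\,\nabla\cdot\vb ,
\end{equation}
and the free boundary $\Gamma:=\partial\Omega\cap\{t>0\}$ moves formally with normal velocity $|\nabla u|-\vb\cdot\vec n$.

\medskip

Diffusion tends to smooth $\Gamma$. On the other hand fronts collide and holes close, and a drift can keep producing such events by folding the support onto itself. We ask how often the free boundary of a general solution can be singular. The answer given here, in dimensions two and three, is that the singular times form a set of measure zero.

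\medskip

\textbf{Literature}

\medskip

For $\vb=0$ the general reference is \cite{V}. Caffarelli and Friedman \cite{CF} proved that a moving free boundary is a H\"older continuous graph $t=T(x)$. Lipschitz and $C^{1,\alpha}$ regularity for large times are due to Caffarelli, V\'azquez and Wolanski \cite{CVW} and to Caffarelli and Wolanski \cite{CW}, and higher regularity to Daskalopoulos and Hamilton \cite{DH} and Koch \cite{Ko}. Kienzler, Koch and V\'azquez \cite{KKV} showed that flat solutions are smooth. Recently Liu, Wang and Zhou \cite{LWZ} showed that monotonicity in a cone of directions is enough. Some hypothesis is needed for such conclusions, since the pressure is not Lipschitz when a radial hole closes \cite{AG}.

\medskip

For general $\vb$, Kim and Zhang \cite{KZ} extended the Aronson--B\'enilan estimate \cite{AB}. They proved that $\Gamma$ is $C^{1,\alpha}$ wherever there is no waiting time, $u$ is monotone in a cone of directions, and $u_t$ obeys a one-sided bound. Their work was motivated by the traveling waves of \cite{MNR} and by the computations in \cite{Mo}, which suggest that a smooth drift may create singularities. The monotonicity assumption excludes topological changes. It was left open whether it holds anywhere for a given solution.

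\medskip

Regularity for almost every value of a parameter was established by Figalli, Ros-Oton and Serra for the obstacle problem \cite{FRS1} and for the Stefan problem in $\R^3$ \cite{FRS2}. Singular points have been identified with critical points of an arrival time by Engelstein, Kim and Munoz \cite{EKM} for the supercooled Stefan problem, and, at times without collisions, by Collins, Kim and Munoz \cite{CKM} for Hele-Shaw flow with a source. These works rest on an obstacle problem satisfied by the time integral of the solution. No such local equation is available in the presence of a general drift.

\bigskip

\textbf{Discussion of main results and difficulties}

\medskip

We label the streamlines by their initial positions,
\[
\partial_tX(x,t)=-\vb(X(x,t),t),\qquad X(x,0)=x,
\]
and define the \emph{arrival time} and its natural domain by
\[
T(x):=\inf\{t>0:\ \varrho(X(x,t),t)>0\},\qquad \cO:=\{x\notin\supp\varrho_0:\ T(x)<\infty\}.
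\]
The \emph{advancing free boundary} $\Gamma^+$ is the part of $\Gamma$ lying on streamlines that start outside $\supp\varrho_0$. By Lemma \ref{holderT} below, $\Gamma^+=\{(X(x,T(x)),T(x)):x\in\cO\}$. The rest of $\Gamma$ has to be excluded, because it can carry a corner for all times \cite[Theorem 1.7]{KZ}.

A point of $\Gamma^+$ is \emph{regular} if, in a space-time neighborhood of it, $\Gamma$ is a $C^{1,\alpha}$ graph in a spatial direction and $C^{-1}\le|\nabla u|\le C$, $|u_t|\le C$ in $\Omega$. Otherwise it is \emph{singular}. A time is singular if $\Gamma^+$ has a singular point at that time.

\begin{theorem}{\rm[Section \ref{sec:size}]}\label{thmA}
Let $d=2$ or $d=3$, and let $\varrho$ solve \eqref{main} with \eqref{standing}. Then the set of singular times has measure zero. If moreover the initial pressure $u_0$ is continuous and
\begin{equation}\label{growth}
u_0(x)\ge c\,\operatorname{dist}(x,\{u_0=0\})^{2-\varsigma}\quad\text{for some }c,\varsigma>0,
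\end{equation}
then $\Gamma=\Gamma^+$, and the whole free boundary is regular for all $t>0$ outside a closed null set.
\end{theorem}

Condition \eqref{growth} is the one used in \cite{KZ} to exclude waiting times. Since \eqref{standing} asks only for one time derivative, the theorem also applies to bounded solutions of aggregation-diffusion equations, where $\vb=\nabla K*\varrho$ with a smooth kernel $K$ having bounded derivatives.

\medskip

Theorem \ref{thmA} follows from a description of the singular set that is valid in every dimension. We call $x\in\cO$ \emph{critical} if
\[
\limsup_{h\to0}\frac{T(x+h)-T(x)}{|h|}\le0,
\]
and we write $\Sigma$ for the set of critical points. It includes points where $\nabla T=0$, as when a hole focuses, and ridge points of $T$ where two fronts meet head on.

\begin{theorem}{\rm[Theorem \ref{semiconcave}, Lemma \ref{critical} and Theorem \ref{regular}]}\label{thmB}
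Let $d\ge2$. Then $T$ is locally Lipschitz in $\cO$, and the following hold locally uniformly in $\cO$ for small $h$.
\begin{itemize}
\item[(a)] $T(x+h)+T(x-h)-2T(x)\le C|h|^{5/4}$.
\item[(b)] If $x\in\Sigma$, then $T(x+h)\le T(x)+C|h|^2\log(1/|h|)$.
\end{itemize}
The point $(X(x,T(x)),T(x))$ is singular if and only if $x\in\Sigma$.
\end{theorem}

In particular the hypotheses of the regularity theorem of \cite{KZ} hold automatically near every non-critical point.

\begin{theorem}{\rm[Section \ref{sec:size}]}\label{thmC}
For every $d\ge2$ we have $\dim_{\cH}\Sigma\le d-1$. If $d=2$, the singular times have Hausdorff dimension at most $\frac12$. If $d\ge4$, then for almost every $t$ the singular points at time $t$ have Hausdorff dimension at most $d-3$.
\end{theorem}

We do not know whether Theorem \ref{thmA} holds for $d\ge4$, and we do not address regularity beyond $C^{1,\alpha}$.

\medskip

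Let us explain where the difficulty lies. When $\vb=0$, the Newtonian potential $w$ of $\varrho$ solves $w_t=(\Delta w)^m$. This equation is convex, so an average of translates of $w$ is a supersolution. One can then localize with a barrier that vanishes at a single point, as Caffarelli \cite{Ca} did for the Stefan problem; see also the bound on $(D^2w)_-$ by $w_t$ in \cite[Section 3]{FRS2}. Semiconcavity of $T$ is the natural outcome. With a drift, the equation for $w$ acquires a singular integral of $w$. This term has no sign and does not vanish in the empty region, where the equation is fully degenerate. There is no comparison principle for $w$.

\medskip

We nevertheless compare potentials, in frames that move with the streamlines. Suppose that the origin of such a frame stays empty for a further time $\tau$. The Aronson--B\'enilan estimate then gives $u\le C|y|^2/\tau$, whatever the speeds of the approaching fronts. We normalize the potentials at the origin so that the singular integral is controlled by a multiple of $(|y|^2/\tau)^{m/(m-1)}$. An error of this size is absorbed by an explicit barrier, provided that the translates are run on slightly accelerated clocks. (A change of clock was used for first order estimates in \cite{CKM}.) For translations of size $|h|$, each dyadic time scale costs an acceleration of order $|h|^2$. This is the origin of the logarithm in Theorem \ref{thmB}.

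\medskip

In $\R^3$ the logarithm matters. The set $\Sigma$ can be two dimensional, and quadratic flatness is the classical threshold for the Morse--Sard theorem in the plane \cite{Ba}. Moreover the logarithm prevents us from obtaining tangent planes to $\Sigma$. We prove instead that $\Sigma$ satisfies a cone condition between the scales $r$ and $\exp(-r^{-\kappa})$ (Proposition \ref{cone}). We combine this with a quantitative planar Morse--Sard estimate for the modulus $h^2\log(1/h)$, which is close in spirit to Norton's theorem for the Zygmund class \cite{No}.

\section{Preliminaries}

\noindent$\circ$ \textbf{Notations.}

\begin{itemize}
\item We set $k:=\frac m{m-1}$ and $\phi:=\varrho^m$. Note that $m(k-1)=k$, and that $\varrho$ and $\phi$ are constant multiples of $u^{k-1}$ and $u^k$.
\item $C$ and $c$ are positive constants. They may depend on $m$, $d$, $\vb$, $\varrho_0$ and on the compact set of labels and times under consideration.
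\item $B_r:=\{|y|<r\}$ and $A_r:=\{r/2\le|y|\le2r\}$. Averages are denoted by $\avg$.
\item In the frame of the streamline with label $x$ we write
\[
\varrho^x(y,s):=\varrho(y+X(x,s),s),\qquad b^x(y,s):=\vb(y+X(x,s),s)-\vb(X(x,s),s),
\]
and similarly $u^x$, $\phi^x$. The variable $y$ is often omitted. Then $b^x(0,s)=0$ and
\begin{equation}\label{frame}
\partial_s\varrho^x=\Delta\phi^x+\nabla\cdot(\varrho^xb^x),\qquad h\cdot\nabla_x\varrho^x=\big(D_xX(x,s)h\big)\cdot\nabla\varrho^x .
\end{equation}
\end{itemize}

\medskip

\noindent$\circ$ \textbf{Known results.}

\medskip

Problem \eqref{main} has a unique weak solution. It is bounded on bounded time intervals and obeys the comparison principle (see \cite{AL}, \cite{BH} and \cite[Section 2]{KZ}). A bounded weak solution with bounded drift is H\"older continuous in the interior of a cylinder, with exponent and norm depending only on $m$, $d$ and these bounds \cite{DiB,KZ0}. Consequently $u$ is a classical solution in $\Omega$. We fix $\nu\in(0,\frac12)$ such that $2\nu$ is an admissible H\"older exponent in all uses of this estimate below.

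We use two theorems from \cite{KZ}, numbered as in the arXiv version. The first is \cite[Theorem 1.1]{KZ}: for $0<t_1<t_2$ we have $\Delta u\ge-C$ on $[t_1,t_2]$. By \eqref{pressure} it gives
\begin{equation}\label{AB}
D_tu:=u_t-\vb\cdot\nabla u\ge|\nabla u|^2-Cu\quad\text{in }\Omega\cap\{t_1\le t\le t_2\}.
\end{equation}
For the second, a free boundary point $(X(x,t),t)$ is said to be \emph{of type two} if there are $C_*>0$ and $\beta>1$ such that, for small $s>0$ and $|y|\le C_*s^\beta$, we have $u^x(y,t-s)=0<u^x(y,t+s)$.

\begin{theorem}[{\cite[Theorem 1.4]{KZ}}]\label{KZthm}
Let $u$ be the pressure of a weak solution in $B_2\times(-2,2)$, with $\Delta u$ bounded from below and with all free boundary points uniformly of type two. Suppose that $u(\cdot,t)$ is non-decreasing along all directions of a cone with axis $\mu$, and that $u_t\le A(\mu\cdot\nabla u+u+1)$ for some $A$. Then $\Gamma$ is a $C^{1,\alpha}$ hypersurface in $B_{1/2}\times(-\frac12,\frac12)$ for some $\alpha\in(0,1)$.
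\end{theorem}

\noindent$\circ$ \textbf{First estimates along streamlines.}

\begin{lemma}\label{harnack}
For $0<t_1\le s<s'\le t_2$ and all $x,y$,
\[
u^x(y,s)\le C\,u^x(0,s')+C\frac{|y|^2}{s'-s}.
\]
In particular $\varrho^x(0,s)>0$ if and only if $s>T(x)$.
\end{lemma}

\begin{proof}
The maps $X(\cdot,s)$ are uniformly bi-Lipschitz. So \eqref{AB} shows that $\tilde u(x,s):=u(X(x,s),s)$ satisfies $\tilde u_s\ge c|\nabla\tilde u|^2-C\tilde u$ where it is positive. Along the segment from $(x',s)$ to $(x,s')$, the derivative of $e^{Cs}\tilde u$ is therefore at least $-C|x-x'|^2/(s'-s)^2$, as long as $\tilde u>0$. Integrate up to $s'$, or up to the first zero of $\tilde u$.
\end{proof}

\begin{lemma}\label{barrier}
There is $\e_0>0$ with the following property. Let $0\le s\le t_2$, $0<\tau\le\e_0$ and $R>0$. If $u^x\le\e_0|y|^2/\tau$ on the parabolic boundary of $B_R\times(s,s+\tau)$, then $T(x)\ge s+\tau$.
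\end{lemma}

\begin{proof}
Since $|b^x|\le C|y|$ and $|\nabla b^x|\le C$, the function $g(t)|y|^2$ is a supersolution of the pressure equation in the frame of $x$ whenever $g'\ge C(g^2+g)$. This holds for $g(t)=2\e_0/(s+2\tau-t)$ if $\e_0$ is small. By comparison $u^x(0,s+\tau)=0$.
\end{proof}

As $u$ is bounded, Lemma \ref{barrier} shows that the support of $\varrho$ is bounded on bounded time intervals. It also shows that $T$ has a positive lower bound on compact sets disjoint from $\supp\varrho_0$. The next lemma is in the spirit of \cite{CF} and \cite[Section 4]{KZ}.

\begin{lemma}\label{holderT}
For every $t_2>0$, the function $\min\{T,t_2\}$ is locally H\"older continuous in $\R^d\setminus\supp\varrho_0$.
\end{lemma}

\begin{proof}
Let $E$ be a compact set disjoint from $\supp\varrho_0$. Choose $r_0,t_1>0$ such that $\min\{T,t_2\}\ge2t_1$ on the $r_0$-neighborhood of $E$. Fix $x\in E$ and put $t_0=\min\{T(x),t_2\}$. For $0<\tau\le t_0-t_1$ let $R(\tau)$ be the largest $R\le r_0$ such that $T\ge t_0-\tau$ in $x+B_R$. Thus $R(t_0-t_1)=r_0$.

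Let $R=R(\tau)$ and $|x'-x|<R/2$. Then $u^{x'}(\cdot,t_0-\tau)=0$ in $B_{cR}$. By Lemma \ref{harnack}, applied to $x$ with $s'=t_0$, we have $u^{x'}\le CR^2/\tau$ in $B_{cR}\times[t_0-\tau,t_0-\tau/2]$. Lemma \ref{barrier} gives $T(x')\ge t_0-\tau+c_1\tau$ for a small fixed $c_1>0$. Hence $R((1-c_1)\tau)\ge R(\tau)/2$, and by iteration $R(\tau)\ge c\,\tau^{1/\theta}$ for some $\theta\in(0,1]$. This means that $T(x')\ge t_0-C|x-x'|^\theta$ for $x'$ near $x$. Now exchange $x$ and $x'$.
\end{proof}

\section{Potentials along Streamlines}\label{sec:pot}

All functions and distributions in this section vanish near the origin and are supported in a fixed ball. Let $\mathcal G$ be the fundamental solution, $\Delta\mathcal G=\delta_0$, and let $n$ be the largest integer smaller than $2k$. We define the \emph{normalized potential}
\[
\N q:=\mathcal G*q-\big(\text{Taylor polynomial of degree $n$ of $\mathcal G*q$ at }0\big).
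\]
The polynomial is harmonic, so $\Delta\N q=q$. Also $\N\Delta f=f$.

Write $\|f\|_r:=\|f(r\,\cdot)\|_{C^\nu(A_1)}$, and set
\begin{gather*}
|f|_j:=\sum_{r\in2^{\mathbb Z}}r^{\,j-2k}\|f\|_r\qquad(j=0,1,2),\\
[q]:=\inf\big\{|F|_0+|G|_1+|f|_2:\ q=\partial_{il}F_{il}+\nabla\cdot G+f\big\}.
\end{gather*}
For a vector field $\beta$ with $\beta(0)=0$ let $\|\beta\|:=\sum_{j=1}^4\|D^j\beta\|_\infty$. Since $|\beta(y)|\le\|\beta\|\,|y|$, the product rule gives
\begin{equation}\label{product}
[\nabla\cdot(\beta f)]\le C\|\beta\|\,|f|_2,\qquad [\nabla\cdot(\beta\,\nabla\cdot G)]\le C\|\beta\|\,|G|_1 .
\end{equation}

\begin{lemma}\label{CZ}
For H\"older continuous $q$, or for any $q$ with $[q]<\infty$, and for $\beta(0)=0$, we have
\[
|\N q(y)|\le C[q]\,|y|^{2k},\qquad \big|\N\nabla\cdot(\beta q)(y)-\beta\cdot\nabla\N q(y)\big|\le C\|\beta\|\,[q]\,|y|^{2k}.
\]
\end{lemma}

The proof is in Appendix \ref{appA}. The second bound is the important one: its two terms each involve one derivative more than $[q]$ controls, but their difference does not.

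\medskip

For the rest of the paper $B\Subset B'\Subset\cO$ are concentric balls, $T\in C^\theta(B')$ for some $\theta\in(0,1]$, and $t_1:=\frac14\inf_{B'}T$.

\begin{lemma}\label{norms}
Let $x\in B$, $0<\tau\le\min\{t_1,\frac12\}$ and $2t_1\le s\le T(x)-\tau$. Put $\Lambda=\log(1/\tau)$. Then $\varrho^x(s)=0$ in $B_{c\tau^{1/\theta}}$, and $\|\varrho^x(s)\|_r\le C(r^2/\tau)^{k-1}$ for all $r>0$. Moreover
\begin{equation}\label{basic}
\begin{gathered}
\tau^k|\phi^x(s)|_0\le C\Lambda,\qquad \tau^k|\varrho^x(s)|_2\le C\tau\Lambda,\\
\tau^k|\varrho^x(s)|_1\le C\tau^{1-1/\theta},\qquad\tau^k|\varrho^x(s)|_0\le C\tau^{1-2/\theta}.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
The first claim is the H\"older continuity of $T$. The function $(\tau/r^2)^{k-1}\varrho^x(ry,s+\tau t)$ is bounded by $C$ on $B_4\times(-1,\frac12)$, by Lemma \ref{harnack} with $s'=s+\tau$. It solves \eqref{main} with the drift $\frac\tau rb^x(ry,s+\tau t)$, which is bounded independently of $r$. The interior H\"older estimate gives the bound on $\|\varrho^x(s)\|_r$, and hence $\|\phi^x(s)\|_r\le C(r^2/\tau)^k$. To get \eqref{basic}, sum over the dyadic $r$ between $c\tau^{1/\theta}$ and $C$. There are at most $C\Lambda$ of them.
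\end{proof}

We record three consequences of \eqref{frame}, \eqref{product} and \eqref{basic}. They hold whenever all intermediate labels and times satisfy the hypotheses of Lemma \ref{norms} with the same $\tau$. Integration in $s$ gives
\begin{equation}\label{time}
\tau^k\big[\varrho^x(s')-\varrho^x(s)\big]\le C|s'-s|\,\Lambda .
\end{equation}
Integration in $x$ gives
\begin{equation}\label{space1}
\varrho^{x+h}(s)-\varrho^x(s)=\nabla\cdot G\quad\text{with }\ \tau^k|G|_1\le C|h|\,\tau^{1-1/\theta}.
\end{equation}
Finally, put $\xi_z=D_xX(x+zh,s)h$ and $\zeta_z=D^2_xX(x+zh,s)[h,h]$. Taylor's formula reads
\begin{equation}\label{taylor}
\varrho^{x+h}-\varrho^x-\xi_0\cdot\nabla\varrho^x=\int_0^1(1-z)\big(D^2\varrho^{x+zh}\xi_z\cdot\xi_z+\zeta_z\cdot\nabla\varrho^{x+zh}\big)\,dz
\end{equation}
in the sense of distributions, at time $s$. Therefore
\begin{equation}\label{space2}
\tau^k\big[\varrho^{x+h}(s)-\varrho^x(s)-\xi_0\cdot\nabla\varrho^x(s)\big]\le C|h|^2\tau^{1-2/\theta}.
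\end{equation}

\section{Comparison with Averages of Translates}

This section contains the main estimate. It says that the streamlines surrounding $x_0$ cannot all stay empty much longer, on average, than the streamline of $x_0$. We allow general averages, and an initial delay $a_0$, because both are needed in Proposition \ref{cone}.

\medskip

Fix $L\ge1$. Consider finitely many points $x_i=x_0+h_i\in B$ with $x_0\in B$, and numbers $p_i\ge0$, $\delta_i>0$, $\ell_i\in\R$ such that
\begin{equation}\label{config}
\sum p_i=1,\quad\sum p_ih_i=0,\quad\sum p_i\ell_i=0,\quad |h_i|^\theta\le\delta_i,\quad|\ell_i|\le L\delta_i .
\end{equation}
If $\theta<1$ we require all the $\delta_i$ to be equal. Put
\[
t_0=T(x_0),\quad\ud=\min\delta_i,\quad\od=\max\delta_i,\quad\LL=\log(1/\ud),\quad\cE=\LL\sum p_i\big(\delta_i^2+|\ell_i|\delta_i^{1/3}\big).
\]

\begin{proposition}\label{comparison}
There are $M\ge1$ and $\bar\tau,c_0>0$, independent of the configuration \eqref{config}, such that the following holds. Suppose that
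\[
\od\le c_0,\qquad\LL\,\od^{\,1/3}\le c_0,\qquad\od^{\,2/3}\le\tau_0\le\bar\tau,\qquad M\cE\le a\le\ud,\qquad a_0\in\{0,3a\},
\]
and that
\begin{equation}\label{initial}
\N\Big(\varrho^{x_0}(t_0-\tau_0)-\sum p_i\,\varrho^{x_i}(t_0-\tau_0-a_0)\Big)\le\frac aM\,\tau_0^{-k}|y|^{2k}\quad\text{in }\R^d.
\end{equation}
Then $T(x_i)<t_0+\ell_i+2a-a_0$ for at least one $i$.
\end{proposition}

\begin{proof}
Suppose on the contrary that
\begin{equation}\label{contrary}
T(x_i)\ge t_0+\ell_i+2a-a_0\quad\text{for all }i.
\end{equation}
We will choose constants in the order $M_0,M_1,M_2,\bar\tau,M,\e_1,c_0$. Generic constants $C$ may depend on $L$ and $M_0$, but not on the later ones. Throughout, $t\in[-\tau_0,0)$, $\tau=-t$ and $\Lambda=\log(1/\tau)$.

\medskip

\textbf{Step 1: the clocks.} Let $\sigma_i=\delta_i^{2/3}$ and $\mu_i(t)=\ell_i\sigma_i^{-1}\chi_{\{\tau<\sigma_i\}}$, and define
\[
\omega(t):=\sum p_i\Big(\frac{\delta_i^2}{\tau+\delta_i}+\LL\,\delta_i\,\chi_{\{\tau<M_0\delta_i\}}+\LL\,|\ell_i|\,\delta_i^{-1/3}\chi_{\{\tau<\sigma_i\}}\Big).
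\]
Then $\int_{-\tau_0}^0\omega\le C\cE$. For large $M$ the number $a_1:=a-M_2\int_{-\tau_0}^0\omega$ lies in $[a/2,a]$. Set
\[
\lambda(t):=M_2\,\omega(t)+\frac{a_1}{2\sqrt{\tau_0\tau}},\qquad\text{so that}\quad\int_{-\tau_0}^0\lambda=a .
\]
The function $\lambda$ is non-decreasing, piecewise smooth and left continuous. All time derivatives below are left derivatives. Define
\[
\hat s(t):=t_0-\tau_0-a_0+\int_{-\tau_0}^t\Big(1+\lambda-\sum p_j\mu_j\Big),\qquad s_i(t):=\hat s(t)+\int_{-\tau_0}^t\mu_i .
\]
We work on the interval $\tau_*\le\tau\le\tau_0$, where $\tau_*:=\e_1a$. There
\begin{equation}\label{small}
|\mu_i|\le L\,\od^{\,1/3},\qquad\lambda\le CM_2\,\LL\,\od^{\,2/3}+(\od^{\,1/3}/\e_1)^{1/2},\qquad\Lambda\le3\LL .
\end{equation}
For the last bound we used $a\ge\ud^2$ and $c_0\le\e_1$. In particular $\lambda$ and $\mu_i$ are as small as we wish when $c_0$ is small.

Since $\int_{-\tau_0}^0\mu_i=\ell_i$ and $\sum p_j\ell_j=0$, we have $s_i(0)=t_0+\ell_i+a-a_0$. As $\dot s_i\ge\frac12$, \eqref{contrary} gives
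\begin{equation}\label{room}
s_i(t)\le T(x_i)-a-\tau/2 .
\end{equation}
Using $\sum p_j\ell_j=0$ again,
\[
\Big|\int_{-\tau_0}^t\sum p_j\mu_j\Big|=\Big|\int_t^0\sum p_j\mu_j\Big|\le\frac\tau{10}.
\]
Also $T\ge t_0-C\delta_i$ on the segment $[x_0,x_i]$, and $a\le\delta_i$. So we can fix $M_0\ge1$ such that
\begin{equation}\label{valid}
\tau\ge M_0\delta_i\quad\Longrightarrow\quad\max\{t_0+t,\ \hat s(t),\ s_i(t)\}\le\min_{[x_0,x_i]}T-\tau/2 .
\end{equation}
For small $c_0$ we have $M_0\delta_i\le\sigma_i$, and for small $\bar\tau$ all these times exceed $2t_1$. Finally
\[
|s_i-t_0-t|\le4a+|\ell_i|\chi_{\{\tau<\sigma_i\}}+\sum p_j|\ell_j|\chi_{\{\tau<\sigma_j\}},
\]
and therefore
\begin{equation}\label{shift}
\Lambda\sum p_i|s_i-t_0-t|\le4a\Lambda+C\omega .
\end{equation}

\medskip

\textbf{Step 2: the equation for the potential.} Write
\begin{gather*}
\varrho^0=\varrho^{x_0}(t_0+t),\quad b^0=b^{x_0}(t_0+t),\quad\varrho^i=\varrho^{x_i}(s_i(t)),\quad b^i=b^{x_i}(s_i(t)),\\
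\bar\varrho=\sum p_i\varrho^i,\qquad q=\varrho^0-\bar\varrho,\qquad V=\N q .
\end{gather*}
By \eqref{room}, the bounds \eqref{basic} apply to $\varrho^0$ and to every $\varrho^i$. Since $q$ is H\"older continuous, $V$ is $C^2$ in $y$. Applying $\N$ to \eqref{frame} we find
\begin{equation}\label{Veq}
V_t=(\varrho^0)^m-\sum p_i\dot s_i(\varrho^i)^m+b^0\cdot\nabla V+H,
\end{equation}
where
\[
H=\big(\N\nabla\cdot(b^0q)-b^0\cdot\nabla\N q\big)-\N q',\qquad q'=\nabla\cdot\sum p_i(\dot s_ib^i-b^0)\varrho^i .
\]
We claim that
\begin{equation}\label{Hbound}
|H|\le C\big(\omega+a\Lambda+\lambda\tau\Lambda\big)\,\tau^{-k}|y|^{2k}.
\end{equation}
By Lemma \ref{CZ} it suffices to bound $\tau^k[q]$ and $\tau^k[q']$ by $C(\omega+a\Lambda+\lambda\tau\Lambda)$.

\smallskip

\emph{Estimate of $q$.} Since $\sum p_ih_i=0$, we have $-q=\sum p_iq_i$ with
\[
q_i=\varrho^i-\varrho^0-\big(D_xX(x_0,t_0+t)h_i\big)\cdot\nabla\varrho^0 .
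\]
Let $\tau\ge M_0\delta_i$. Then $|h_i|^2\tau^{1-2/\theta}\le\tau(\delta_i/\tau)^{2/\theta}\le\delta_i^2/\tau$. By \eqref{valid} we may use \eqref{space2} and \eqref{time}, which give
\[
\tau^k[q_i]\le C\frac{\delta_i^2}{\tau+\delta_i}+C|s_i-t_0-t|\Lambda .
\]
Let $\tau<M_0\delta_i$. If $\theta=1$, we estimate the three terms of $q_i$ separately by \eqref{basic} and obtain
\[
\tau^k[q_i]\le C\tau\Lambda+C\delta_i\le C\LL\delta_i .
\]
If $\theta<1$, then $\tau<M_0\delta_i$ holds for all $i$ at once, and we estimate $q$ itself term by term: $\tau^k[q]\le C\tau\Lambda\le C\LL\delta_i$. In all cases \eqref{shift} yields $\tau^k[q]\le C(\omega+a\Lambda)$.

\smallskip

\emph{Estimate of $q'$.} Write $\dot s_ib^i-b^0=\beta_i+\beta_i'$, where $\beta_i$ is the derivative of $b^x(t_0+t)$ at $x=x_0$ in the direction $h_i$. Both fields vanish at $y=0$. Moreover $\sum p_i\beta_i=0$, and
\[
\|\beta_i\|\le C|h_i|,\qquad\|\beta_i'\|\le C\Big(\delta_i^2+|s_i-t_0-t|+\lambda+|\mu_i|+\sum p_j|\mu_j|\Big).
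\]
By \eqref{product} and \eqref{basic}, $\tau^k[\nabla\cdot(\beta_i'\varrho^i)]\le C\|\beta_i'\|\tau\Lambda$. We have $|\mu_i|\tau\Lambda\le3\LL|\ell_i|\chi_{\{\tau<\sigma_i\}}$. With \eqref{shift}, the total contribution of the $\beta_i'$ is at most $C(\omega+a\Lambda+\lambda\tau\Lambda)$.

Next let $\varrho^*=\varrho^{x_0}(\hat s(t))$ if $\tau\ge M_0\ud$, and $\varrho^*=0$ otherwise. By \eqref{valid}, $\varrho^*$ satisfies \eqref{basic}. Since $\sum p_i\beta_i=0$,
\[
\sum p_i\beta_i\varrho^i=\sum p_i\beta_i(\varrho^i-\varrho^*).
\]
If $\tau\ge\sigma_i$, then $s_i=\hat s$. So \eqref{space1} and \eqref{product} give
\[
\tau^k\big[\nabla\cdot(\beta_i(\varrho^i-\varrho^*))\big]\le C|h_i|^2\tau^{1-1/\theta}\le C\frac{\delta_i^2}{\tau+\delta_i}.
\]
If $\tau<\sigma_i$, we treat $\varrho^i$ and $\varrho^*$ separately and get the bound $C\delta_i\tau\Lambda$. This is again at most $C\delta_i^2/(\tau+\delta_i)$, because $\tau^2\Lambda\le C\tau^{3/2}\le C\delta_i$. The claim \eqref{Hbound} follows.

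\medskip

\textbf{Step 3: the barrier.} Let $\gamma=\lambda/M_1$ and $\Phi=\gamma(t)\,\tau^{1-k}|y|^{2k}$. We show that
\begin{equation}\label{VPhi}
V\le\Phi\quad\text{for }\tau_*\le\tau\le\tau_0 .
\end{equation}
At $\tau=\tau_0$ we have $\gamma\tau_0\ge a/(4M_1)$. So \eqref{VPhi} holds there by \eqref{initial} if $M\ge4M_1$.

Suppose that \eqref{VPhi} fails. We have $|V|\le C'(1+|y|^n)$ for some $C'$, with $n<2k$, and $\Phi$ can only jump upwards. Hence for a small $\eta>0$ the function $V-\Phi-\eta(t+2\tau_0)$ reaches zero for a first time, at some point $(y,t)$ with $t>-\tau_0$. At this point $\nabla V=\nabla\Phi$,
\begin{equation}\label{touch}
V_t>(k-1)\gamma\,\tau^{-k}|y|^{2k},\qquad\text{and}\qquad\varrho^0-\bar\varrho=\Delta V\le z:=C\gamma\,\tau^{1-k}|y|^{2k-2}.
\end{equation}

With respect to the weights $p_i$, the numbers $\dot s_i$ have mean $1+\lambda$. Their variance is at most $\sum p_i\mu_i^2\le L\omega\le L\lambda/M_2$. So for large $M_2$, H\"older's inequality gives
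\[
\sum p_i\dot s_i(\varrho^i)^m\ge\Big(\sum p_i\dot s_i^{\,1-k}\Big)^{1-m}\bar\varrho^{\,m}\ge\Big(1+\lambda-C\sum p_i\mu_i^2\Big)\bar\varrho^{\,m}\ge\Big(1+\frac\lambda2\Big)\bar\varrho^{\,m}.
\]
On the other hand, by convexity and the identity $m(k-1)=k$,
\[
(\varrho^0)^m\le(\bar\varrho+z)^m\le\Big(1+\frac\lambda2\Big)\bar\varrho^{\,m}+C\lambda^{1-m}z^m\le\Big(1+\frac\lambda2\Big)\bar\varrho^{\,m}+CM_1^{1-m}\gamma\,\tau^{-k}|y|^{2k}.
\]
We also have $|b^0\cdot\nabla\Phi|\le C\tau\,\gamma\,\tau^{-k}|y|^{2k}$, together with $\omega\le\lambda/M_2$ and $a\le4\lambda\sqrt{\tau_0\tau}$. Inserting these bounds and \eqref{Hbound} in \eqref{Veq},
\[
V_t\le C\Big(M_1^{1-m}+\tau+\frac{M_1}{M_2}+M_1\sqrt{\tau_0\tau}\,\Lambda\Big)\gamma\,\tau^{-k}|y|^{2k}.
\]
Choose $M_1$ large, then $M_2$ large, then $\bar\tau$ small. The coefficient becomes smaller than $k-1$, which contradicts \eqref{touch}. This proves \eqref{VPhi}.

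\medskip

\textbf{Step 4: conclusion.} Take $\tau=\tau_*$. By \eqref{room} and Lemma \ref{harnack}, $\bar\varrho\le C(|y|^2/a)^{k-1}$. For H\"older continuous $f$,
\[
\avg_{\partial B_r}\N f=\frac1d\int_0^rr'\avg_{B_{r'}}f\,dr' .
\]
We average the inequality $\N\varrho^0\le\Phi+\N\bar\varrho$ over $\partial B_{2r}$ and use $\varrho^0\ge0$. This gives
\[
\avg_{B_r}\varrho^0\le C\big(\gamma+\e_1^{k-1}\big)(r^2/\tau_*)^{k-1}\quad\text{for all }r>0 .
\]
By Lemma \ref{norms} we also have $\|\varrho^0\|_r\le C(r^2/\tau_*)^{k-1}$. So $(\tau_*/r^2)^{k-1}\sup_{A_r}\varrho^0$ is small, uniformly in $r$, when $\gamma+\e_1^{k-1}$ is small. By \eqref{small} we can choose $\e_1$ and then $c_0$ so that
\[
u^{x_0}(y,t_0-\tau_*)\le\frac{\e_0|y|^2}{2\tau_*}\quad\text{for all }y .
\]
Lemma \ref{barrier}, with a large $R$, now gives $T(x_0)\ge t_0+\tau_*$. This contradicts $T(x_0)=t_0$.
\end{proof}

\section{Regularity of the Arrival Time}

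\begin{theorem}\label{semiconcave}
The arrival time is locally Lipschitz in $\cO$. Locally uniformly in $\cO$ and for small $h$,
\begin{equation}\label{three}
T(x+h)+T(x-h)-2T(x)\le C\log\frac1{|h|}\,\Big(|h|^2+|h|^{1/3}\,|T(x+h)-T(x-h)|\Big)\le C|h|^{5/4}.
\end{equation}
\end{theorem}

\begin{proof}
Suppose that $T\in C^\theta(B')$, which holds for some $\theta$ by Lemma \ref{holderT}. We apply Proposition \ref{comparison} with $x_0=x$, the two points $x\pm h$, equal weights, and
\[
\delta_\pm=\delta:=|h|^\theta,\qquad\ell_\pm=\pm\ell,\quad\ell:=\tfrac12\big(T(x+h)-T(x-h)\big),\qquad\tau_0=\bar\tau,\qquad a_0=0 .
\]
By \eqref{space2} and Lemma \ref{CZ}, the left side of \eqref{initial} is at most $C|h|^2|y|^{2k}$. So all hypotheses hold for small $h$ with $a=M'\cE$, where $M'$ is a large fixed constant. Since $T(x\pm h)\mp\ell=\frac12(T(x+h)+T(x-h))$, the conclusion is
\begin{equation}\label{threetheta}
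T(x+h)+T(x-h)-2T(x)\le4a\le C\log\frac1\delta\,\big(\delta^2+\delta^{1/3}|\ell|\big)\le C|h|^{5\theta/4}.
\end{equation}

Let $0<\beta\le5\theta/4$ with $\beta\ne1$. For a unit vector $e$ put $f(s)=T(x+se)-T(x)$. By \eqref{threetheta},
\begin{equation}\label{halving}
\frac{f(s)}s\ge\frac{f(2s)}{2s}-Cs^{\beta-1}.
\end{equation}
Iterating up to a fixed scale gives $f(s)\ge-Cs^{\min\{\beta,1\}}$. Exchanging the two points, we see that $T$ is H\"older continuous with exponent $\min\{\beta,1\}$ on a smaller ball. After finitely many repetitions we reach $\theta=1$. Then \eqref{threetheta} is \eqref{three}.
\end{proof}

From now on $\theta=1$.

\begin{lemma}\label{critical}
\begin{itemize}
\item[(i)] If $x\in\cO\setminus\Sigma$, there are a unit vector $e$ and $c>0$ such that $\partial_eT\ge c$ a.e.\ near $x$. In particular $\Sigma$ is closed in $\cO$.
\item[(ii)] If $x\in\Sigma\cap B$, then $T(x+h)\le T(x)+C|h|^2\log(1/|h|)$ for small $h$, uniformly in $x$.
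\end{itemize}
\end{lemma}

\begin{proof}
(i) There is $c>0$ such that $T(x+s_0e)-T(x)\ge3cs_0$ for some arbitrarily small $s_0$ and some unit vectors $e$. For $x'$ near $x$ the same inequality holds with $2c$ in place of $3c$. If $s_0$ is small enough, \eqref{halving} with $\beta=5/4$ gives $T(x'+se)-T(x')\ge cs$ for all $s=2^{-j}s_0$. Hence $\partial_eT(x')\ge c$ wherever $T$ is differentiable.

(ii) Let $f(s)=T(x+se)-T(x)$ and $g(s)=f(s)_+/s$. Since $x$ is critical, $g(s)\to0$ as $s\to0$. By \eqref{three},
\[
f(s)\le2f(s/2)+C\log(1/s)\big(s^2+s^{1/3}|f(s)|\big).
\]
Considering separately the cases $f(s)>0$ and $f(s)\le0$, we obtain
\[
g(s)\le(1+Cs^{1/4})\,g(s/2)+Cs\log(1/s).
\]
Iteration gives $g(s)\le Cs\log(1/s)$.
\end{proof}

Next we show that critical points cannot surround a critical point from all directions, even if they are allowed to lie at very different distances. The reason is that an isotropic average of translates exceeds the potential by a multiple of $\varrho$. Near the free boundary this is much larger than $\varrho^m$, which is the effect of a shift in time.

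\begin{proposition}\label{cone}
There are unit vectors $e_1,\dots,e_N$ and constants $\eta,\kappa,r_0>0$ with the following property. For every $x\in\Sigma\cap B$ and every $r\le r_0$ there is an index $j$ such that no $y\in\Sigma\cap B$ satisfies
\[
\exp(-r^{-\kappa})\le|y-x|\le r\quad\text{and}\quad\Big|\frac{y-x}{|y-x|}-e_j\Big|\le\eta .
\]
\end{proposition}

\begin{proof}
Let $\{e_j\}$ be an $\eta$-net of the unit sphere, and put $\ur=\exp(-r^{-\kappa})$. Suppose that for each $j$ there is such a point $y_j$, and let $v_j=(y_j-x)/|y_j-x|$. We will reach a contradiction for small $r$.

\medskip

\textbf{Step 1: the weights.} Let $P=D_xX(x,T(x))$ and $Q=P^{-1}P^{-\top}$. The eigenvalues of $Q$ lie in a fixed compact subset of $(0,\infty)$. If $\eta$ is small, then $Q=\sum c_j\,v_j\otimes v_j$ with $c_j\ge0$. Indeed, otherwise there is a symmetric matrix $S$ of operator norm one with $Sv_j\cdot v_j\ge0$ for all $j$ and $\operatorname{tr}(SQ)<0$. The $v_j$ are $2\eta$-dense, so $S\ge-4\eta I$, and the largest eigenvalue of $S$ is $1$. Then $\operatorname{tr}(SQ)>0$ for small $\eta$, a contradiction. Note that $\sum c_j=\operatorname{tr}Q\le C$.

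Put $\e=\ur^4$ and $p_j=\e c_j/|y_j-x|^2$ for $j\le N$. Add the point $y_{N+1}=x$ with the weight $p_{N+1}=1-\sum_{j\le N}p_j>0$. Then
\begin{equation}\label{isotropy}
\sum p_j\,P(y_j-x)\otimes P(y_j-x)=\e I .
\end{equation}
Let $x_0=\sum p_jy_j$ and $h_j=y_j-x_0$, so that $|x_0-x|\le C\ur^3$. Take $\delta_j=|h_j|$ for $j\le N$, and $\delta_{N+1}=\ur^2$. Then
\[
\ud=\ur^2,\qquad\od\le2r,\qquad\LL=2r^{-\kappa},\qquad\sum p_j\delta_j^2\le C\e .
\]

Lemma \ref{critical}(ii) at $x$ gives $t_0:=T(x_0)\le T(x)+\e$. The same lemma at $y_j$ then gives $T(y_j)\ge t_0-C_1\LL\delta_j^2$. Define
\[
\ell_j=C_1\LL\Big(\sum p_i\delta_i^2-\delta_j^2\Big).
\]
For $\kappa<1/3$ and small $r$, \eqref{config} holds with $L=1$, and $\cE\le C\LL^2\e$. We take
\[
a=M'\LL^2\e,\qquad a_0=3a,\qquad\tau_0=r^{\nu/k},
\]
with $M'$ large and fixed. For small $r$ all the numerical hypotheses of Proposition \ref{comparison} hold. Also
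\[
T(y_j)\ge t_0+\ell_j-C\LL\e\ge t_0+\ell_j+2a-a_0\quad\text{for every }j .
\]
So we have a contradiction once \eqref{initial} is verified.

\medskip

\textbf{Step 2: verification of \eqref{initial}.} Let $s=t_0-\tau_0$ and $s'=s-3a$. Since $r\ll\tau_0$, Lemma \ref{norms} applies with $\tau=\tau_0/2$ to all labels and times that occur below. In particular all the densities vanish in $B_{c\tau_0}$.

We sum \eqref{taylor} at time $s'$, with $x=x_0$ and $h=h_j$, against the weights $p_j$. The first order terms cancel. On the right side we make three changes, and each costs at most $C\e$ in the norm $\tau_0^k[\,\cdot\,]$.
\begin{itemize}
\item We drop the terms containing $\zeta_z$. This costs $C\e\,\tau_0^k|\varrho|_1\le C\e$.
\item We replace $\xi_z$ by $P(y_j-x)$, from which it differs by at most $C\tau_0\delta_j$. This costs $C\e\tau_0\cdot\tau_0^k|\varrho|_0\le C\e$.
\item We replace $\varrho^{x_0+zh_j}$ by $\varrho^{x_0}$. Since $\varrho\in C^{2\nu}$, their difference has $C^\nu$ norm at most $Cr^\nu$. Its $|\cdot|_0$ norm is then at most $Cr^\nu\tau_0^{-2k}$, and the cost is $C\e r^\nu\tau_0^{-k}=C\e$.
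\end{itemize}
By \eqref{isotropy}, what remains is $\frac\e2\Delta\varrho^{x_0}(s')$. Hence Lemma \ref{CZ} gives
\[
\N\Big(\varrho^{x_0}(s')-\sum p_j\varrho^{y_j}(s')\Big)\le-\frac\e2\varrho^{x_0}(s')+C\e\,\tau_0^{-k}|y|^{2k}.
\]
On the other hand, by \eqref{frame}, \eqref{product} and \eqref{basic},
\[
\N\big(\varrho^{x_0}(s)-\varrho^{x_0}(s')\big)\le\int_{s'}^s\phi^{x_0}+Ca\,\tau_0\log(1/\tau_0)\,\tau_0^{-k}|y|^{2k}.
\]
The function $\phi^{x_0}$ is H\"older continuous in time and vanishes in $B_{c\tau_0}$. So
\[
\int_{s'}^s\phi^{x_0}\le3a\,\phi^{x_0}(s')+Ca^{1+\nu}\tau_0^{-2k}|y|^{2k}.
\]
As $r\to0$, the quantities $\e/a$, $\tau_0\log(1/\tau_0)$ and $a^\nu\tau_0^{-k}$ tend to zero. Thus the left side of \eqref{initial} is at most
\[
3a\,\phi^{x_0}(s')-\frac\e2\varrho^{x_0}(s')+o(a)\,\tau_0^{-k}|y|^{2k}.
\]

If $|y|\ge\tau_0^{1/4}$, then $3a\,\phi^{x_0}(s')\le Ca\le Ca\,\tau_0^{k/2}\,\tau_0^{-k}|y|^{2k}$, which can be included in the last term. If $|y|\le\tau_0^{1/4}$, then $\varrho^{x_0}(s')\le C\tau_0^{\nu/2}$ by H\"older continuity. So
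\[
\frac{3a\,\phi^{x_0}(s')}{\e}\le C\,r^{-2\kappa}\,\tau_0^{\nu(m-1)/2}\,\varrho^{x_0}(s')\le\frac12\varrho^{x_0}(s')
\]
for small $r$, provided $4\kappa<\nu^2(m-1)/k$. This proves \eqref{initial}.
\end{proof}

\section{Non-criticality Implies Smoothness}

\begin{theorem}\label{regular}
Let $x_0\in\cO$ and $t_0=T(x_0)$. The point $Z_0=(X(x_0,t_0),t_0)$ is regular if and only if $x_0\notin\Sigma$.
\end{theorem}

\begin{proof}
If $Z_0$ is regular, then near $x_0$ the graph of the Lipschitz function $T$ is a $C^1$ hypersurface whose normal has a non-zero spatial part. So $T$ is $C^1$ and $\nabla T(x_0)\ne0$.

Conversely let $x_0\notin\Sigma$, and take $e$ and $c$ from Lemma \ref{critical}(i). We will verify the hypotheses of Theorem \ref{KZthm}.

\medskip

\textbf{Step 1: linear growth.} For $(x,t)$ near $(x_0,t_0)$ with $t>T(x)$,
\begin{equation}\label{linear}
c\,(t-T(x))\le u^x(0,t)\le C\,(t-T(x)).
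\end{equation}
For the upper bound let $\tau=t-T(x)$ and $x'=x+C\tau e$, with $C$ so large that $T(x')\ge t+\tau$. Then apply Lemma \ref{harnack} to $x'$.

For the lower bound let $\tau>0$ be small. By Lemma \ref{barrier} there is $y$ with $u^x(y,T(x)-\tau)>\e_0|y|^2/(2\tau)$. Since $T$ is Lipschitz, $|y|\ge c\tau$. For a large fixed $J$, Lemma \ref{harnack} gives
\[
C\,u^x(0,T(x)+J\tau)\ge\Big(\frac{\e_0}{2\tau}-\frac C{J\tau}\Big)|y|^2\ge c\tau .
\]

\medskip

\textbf{Step 2: blow-ups.} Let $(x_j,t_j)\to(x_0,t_0)$ with $\tau_j:=t_j-T(x_j)>0$, and set
\[
u_j(y,t)=\tau_j^{-1}u^{x_j}(\tau_jy,\,t_j+\tau_jt).
\]
These functions solve \eqref{pressure} with drifts that tend to zero locally in $C^\infty_y$. Put $P=D_xX(x_0,t_0)$ and $e'=Pe$. Along a subsequence, the functions $\tau_j^{-1}(T(x_j+\tau_jP^{-1}y)-t_j)$ converge locally uniformly to a Lipschitz function $S$. It satisfies $S(0)=-1$ and $\partial_{e'}S\ge c$.

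By \eqref{linear} and the H\"older estimate, we may also assume that $u_j\to u_\infty$ locally uniformly, with
\[
c\,(t-S(y))_+\le u_\infty\le C\,(t-S(y))_+ .
\]
By interior parabolic estimates the convergence is locally $C^1$ in $\{t>S\}$. There $u_\infty$ is a smooth solution of \eqref{pressure} with zero drift, and $\partial_tu_\infty\ge0$ by \eqref{AB}.

Every directional derivative $v$ of $u_\infty$ in space-time solves
\[
v_t=(m-1)u_\infty\Delta v+2\nabla u_\infty\cdot\nabla v+(m-1)(\Delta u_\infty)\,v .
\]
The set $\{S<0\}$ is connected, being a Lipschitz subgraph in the direction $e'$. Hence the strong maximum principle gives
\begin{equation}\label{smp}
v\ge0\ \text{ in }\{t>S\},\quad v(0,0)=0\qquad\Longrightarrow\qquad v\equiv0\ \text{ in }\{S<t\le0\}.
\end{equation}

\medskip

\textbf{Step 3: monotonicity.} The values $\nabla u_j(0,0)$ and $\partial_tu_j(0,0)$ are those of $\nabla u$ and $D_tu$ at $(X(x_j,t_j),t_j)$. Since the sequence in Step 2 is arbitrary, $\nabla u$ and $D_tu$ are bounded in $\Omega$ near $Z_0$.

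Also $D_tu\ge c$ there. Otherwise \eqref{smp} would apply to $v=\partial_tu_\infty$ for some blow-up. Then $u_\infty(0,t)$ would be constant for $-1<t\le0$, which is false.

So the upper limit $K$ of $\partial_{e'}u/D_tu$ at $Z_0$, taken within $\Omega$, is finite. Blow up along a sequence that realizes it. Then $v=K\partial_tu_\infty-\partial_{e'}u_\infty$ is non-negative and vanishes at the origin. By \eqref{smp}, $u_\infty$ is constant along the direction $(e',-K)$ in $\{S<t\le0\}$. If $K\ge0$, the ray from $(0,-\frac12)$ in this direction stays in $\{t\le0\}$ and reaches $\{t=S\}$, where $u_\infty=0$. This is impossible, because $u_\infty(0,-\frac12)>0$. Hence $K<0$.

With $\mu=-e'/|e'|$ we have shown that
\[
\mu\cdot\nabla u\ge c,\qquad|\nabla u|+|u_t|\le C\qquad\text{in }\Omega\text{ near }Z_0 .
\]
Thus, near $Z_0$, $u$ is monotone in a cone of directions about $\mu$ and $u_t$ is bounded. All nearby free boundary points are uniformly of type two, since $T$ is Lipschitz. Theorem \ref{KZthm} applies to $r^{-1}u(Z_0+r\,\cdot)$ for small $r$, and $Z_0$ is regular.
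\end{proof}

This completes the proof of Theorem \ref{thmB}.

\section{Size of the Singular Set}\label{sec:size}

By Theorem \ref{regular}, the set of singular times is $T(\Sigma)$. Countably many small balls cover $\cO$, so it is enough to study $\Sigma_B:=\Sigma\cap B$ for one small ball $B$. By Lemma \ref{critical}(ii),
\begin{equation}\label{flat}
|T(x)-T(y)|\le C|x-y|^2\log\frac1{|x-y|}\qquad\text{for }x,y\in\Sigma_B .
\end{equation}

Let $r\le r_0$ and $\ur=\exp(-r^{-\kappa})$. A set $S\subset\Sigma_B$ of diameter at most $r$ splits into parts $S_1,\dots,S_N$, according to an index $j$ provided at each point by Proposition \ref{cone}. Let $\pi_j$ be the orthogonal projection onto $e_j^\perp$. Applying the proposition at both $x$ and $y$, we get
\begin{equation}\label{graph}
|x-y|\le\max\big\{\ur,\ C|\pi_j(x-y)|\big\}\qquad\text{for }x,y\in S_j .
\end{equation}
Hence $S$ is covered by $C(r/\ur)^{d-1}$ sets of diameter at most $\ur$.

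Define $r_{n+1}=\exp(-r_n^{-\kappa})$. If $r_0$ is small, then $\log(1/r_n)\ge2^{2^n}$. By induction,
\begin{equation}\label{count}
\Sigma_B\text{ is covered by at most }C^{n+1}r_n^{1-d}\text{ sets of diameter at most }r_n .
\end{equation}

\medskip

\noindent\textbf{Proof of Theorem \ref{thmC}.}
We have $C^n\le r_n^{-\e}$ for every $\e>0$ and all large $n$. So \eqref{count} gives $\dim_\cH\Sigma_B\le d-1$. By \eqref{flat}, $T$ maps each set of the covering into an interval of length $Cr_n^2\log(1/r_n)$. For $d=2$ this gives $\dim_\cH T(\Sigma_B)\le\frac12$.

In general, let $N_n(t)$ be the number of these intervals that contain $t$. Then $\int N_n(t)\,dt\le r_n^{3-d-\e}$ for large $n$. By Fatou's lemma, $\liminf_nr_n^{d-3+2\e}N_n(t)=0$ for almost every $t$. Hence $\dim_\cH(\Sigma_B\cap\{T=t\})\le d-3$ for almost every $t$, when $d\ge4$. \hfill$\Box$

\medskip

For $d=3$ this count gives nothing, and we need to exploit the fact that $T$ varies little along chains of critical points. We use the following elementary fact, which is proved in Appendix \ref{appB}.

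\begin{lemma}\label{chain}
Let $G\subset\R^2$ be a connected finite union of closed squares from a grid of side $\delta$. Any two squares of $G$ are joined by a chain of at most $C\cH^1(\partial G)/\delta$ squares of $G$ in which consecutive squares touch.
\end{lemma}

\begin{lemma}\label{sard}
Let $d=3$, and let $S\subset\Sigma_B$ have diameter at most $r$, with $r$ small. Then the outer measure of $T(S)$ is at most $Cr^2/\log(1/r)$.
\end{lemma}

\begin{proof}
It suffices to treat one part $S_j$. Let $Y=\pi_j(S_j)\subset\R^2$. For dyadic $\delta\in[\ur,r]$, let $G_\delta$ be the union of the closed dyadic squares of side $\delta$ that meet $Y$.

By \eqref{graph} and \eqref{flat}, the values of $T$ at two points of $S_j$ lying over touching squares differ by at most $C\delta^2\log(1/\delta)$. We apply Lemma \ref{chain} to each component of $G_\delta$ and sum. This gives
\begin{equation}\label{perimeter}
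|T(S_j)|\le C\,\delta\log(1/\delta)\,\cH^1(\partial G_\delta).
\end{equation}

Each edge of $\partial G_\delta$ belongs to a grid square that does not meet $Y$. The concentric square of side $\delta/3$ is contained in $\{\delta/3\le\operatorname{dist}(\cdot,Y)\le3\delta\}$. So $\delta\,\cH^1(\partial G_\delta)$ is at most a constant times the area of this set. As $\delta$ varies these sets have bounded overlap, and they lie in a disc of radius $Cr$. Therefore
\[
\sum_\delta\delta\,\cH^1(\partial G_\delta)\le Cr^2 .
\]
Divide \eqref{perimeter} by $\log(1/\delta)$ and sum over $\delta$. The lemma follows, since
\[
\sum_{\ur\le\delta\le r}\frac1{\log(1/\delta)}\ge c\log\frac{\log(1/\ur)}{\log(1/r)}\ge c\log\frac1r .\qedhere
\]
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thmA}.}
For $d=2$ the first claim is contained in Theorem \ref{thmC}. For $d=3$, \eqref{count} and Lemma \ref{sard} give
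\[
|T(\Sigma_B)|\le\frac{C^{n+2}}{\log(1/r_n)}\le C^{n+2}\,2^{-2^n}\longrightarrow0\quad\text{as }n\to\infty .
\]

Now let $u_0$ be continuous and satisfy \eqref{growth}. By \cite[Theorem 1.2]{KZ}, every point of $\Gamma$ is of type two. A streamline issued from $\{u_0>0\}$ stays in $\Omega$, by continuity and Lemma \ref{harnack}. So the label of a point of type two does not belong to $\supp\varrho_0$, and $\Gamma=\Gamma^+$. The singular points form a closed subset of $\Gamma$, and $\Gamma$ is compact over compact intervals of positive times. Hence the set of singular times is closed in $(0,\infty)$. \hfill$\Box$

\appendix

\section{Proof of Lemma \ref{CZ}}\label{appA}

Let $q=\partial_{il}F_{il}+\nabla\cdot G+f$. Take a dyadic partition of unity $\{\chi_r\}$ with $\chi_r$ supported in $A_r$, and put
\[
q_r=\partial_{il}(\chi_rF_{il})+\nabla\cdot(\chi_rG)+\chi_rf .
\]
Both expressions in the lemma are linear in $q$, as distributions. It suffices to bound them, for $q=q_r$ and $\|\beta\|\le1$, by
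\[
C\big(\|F\|_r+r\|G\|_r+r^2\|f\|_r\big)(|y|/r)^{2k}.
\]
The operator $\N$ commutes with dilations in the natural way. The field $\beta(r\,\cdot)/r$ has bounded norm, because $r$ is bounded above. So we may assume that $r=1$, and that $F,G,f$ are supported in $A_1$ with $C^\nu$ norms at most one.

By the Schauder estimates, $v=\N q$ is bounded in $C^\nu(B_{16})$. The distributions $q$ and $\nabla\cdot(\beta q)$ are supported in $A_1$, have order at most three, and have bounded norms. Their Newtonian potentials are harmonic off $A_1$, and their Taylor coefficients at the origin are bounded. Hence
\[
|v|+|y|\,|\nabla v|+|\N\nabla\cdot(\beta q)|\le\begin{cases}C|y|^{n+1}&\text{for }|y|\le1/4,\\ C|y|^n&\text{for }|y|\ge4.\end{cases}
\]
Since $n<2k\le n+1$ and $|\beta|\le|y|$, this proves the first estimate everywhere. It proves the second one outside $\{1/4<|y|<4\}$.

It remains to bound $Z=\N\nabla\cdot(\beta q)-\beta\cdot\nabla v$ in $B_8$. The third derivatives of $v$ cancel in
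\[
\Delta Z=\nabla\cdot(\beta\Delta v)-\Delta(\beta\cdot\nabla v)=(\nabla\cdot\beta)\Delta v-2\,\partial_i\beta_l\,\partial_{il}v-\Delta\beta\cdot\nabla v .
\]
The right side has the form $\partial_{il}\tilde F_{il}+\nabla\cdot\tilde G+\tilde f$, with $\tilde F,\tilde G,\tilde f$ bounded in $C^\nu(B_{16})$. We cut these functions off outside $B_{12}$ and take the Newtonian potential. This produces a bounded function $Z'$ such that $Z-Z'$ is harmonic in $B_{12}$. As $Z$ is bounded near $\partial B_8$, the maximum principle gives $|Z|\le C$ in $B_8$. \hfill$\Box$

\section{Proof of Lemma \ref{chain}}\label{appB}

Since $G$ is a continuum in the plane, each component $U$ of $\R^2\setminus G$ has connected boundary \cite[Chapter V]{Ne}. This boundary is a union of edges of $\partial G$, and different components have no edge in common.

Join two points of $G$ by a segment. Its length is at most $\operatorname{diam}G\le\cH^1(\partial G)$. We travel along it, and whenever it enters a component $U$, we follow a simple path in $\partial U$ to the last point of the segment that lies in $\overline U$. Each $U$ is used at most once. We obtain a path in $G$ of length at most $2\cH^1(\partial G)$.

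Choose points along this path at distances at most $\delta/2$, and for each of them a square of $G$ containing it. Two grid squares at distance less than $\delta$ touch, so these squares form the required chain. \hfill$\Box$

\begin{thebibliography}{99}

\bibitem{AL} H. W. Alt and S. Luckhaus, Quasilinear elliptic-parabolic differential equations, \emph{Math. Z.} 183 (1983).

\bibitem{AB} D. G. Aronson and P. B\'enilan, R\'egularit\'e des solutions de l'\'equation des milieux poreux dans $\R^N$, \emph{C. R. Acad. Sci. Paris} 288 (1979).

\bibitem{AG} D. G. Aronson and J. Graveleau, A self-similar solution to the focusing problem for the porous medium equation, \emph{European J. Appl. Math.} 4 (1993).

\bibitem{Ba} S. M. Bates, Toward a precise smoothness hypothesis in Sard's theorem, \emph{Proc. Amer. Math. Soc.} 117 (1993).

\bibitem{BH} M. Bertsch and D. Hilhorst, A density dependent diffusion equation in population dynamics: stabilization to equilibrium, \emph{SIAM J. Math. Anal.} 17 (1986).

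\bibitem{Ca} L. A. Caffarelli, Some aspects of the one-phase Stefan problem, \emph{Indiana Univ. Math. J.} 27 (1978).

\bibitem{CF} L. A. Caffarelli and A. Friedman, Regularity of the free boundary of a gas flow in an $n$-dimensional porous medium, \emph{Indiana Univ. Math. J.} 29 (1980).

\bibitem{CVW} L. A. Caffarelli, J. L. V\'azquez and N. I. Wolanski, Lipschitz continuity of solutions and interfaces of the $N$-dimensional porous medium equation, \emph{Indiana Univ. Math. J.} 36 (1987).

\bibitem{CW} L. A. Caffarelli and N. I. Wolanski, $C^{1,\alpha}$ regularity of the free boundary for the $N$-dimensional porous media equation, \emph{Comm. Pure Appl. Math.} 43 (1990).

\bibitem{CKM} C. Collins, I. Kim and S. Munoz, Space-time geometry of Hele-Shaw flow, arXiv:2608.16509.

\bibitem{DH} P. Daskalopoulos and R. Hamilton, Regularity of the free boundary for the porous medium equation, \emph{J. Amer. Math. Soc.} 11 (1998).

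\bibitem{DiB} E. DiBenedetto, Continuity of weak solutions to a general porous medium equation, \emph{Indiana Univ. Math. J.} 32 (1983).

\bibitem{EKM} M. Engelstein, I. Kim and S. Munoz, Regularity of the free boundary for the supercooled Stefan problem in arbitrary dimensions, arXiv:2512.10136.

\bibitem{FRS1} A. Figalli, X. Ros-Oton and J. Serra, Generic regularity of free boundaries for the obstacle problem, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 132 (2020).

\bibitem{FRS2} A. Figalli, X. Ros-Oton and J. Serra, The singular set in the Stefan problem, \emph{J. Amer. Math. Soc.} 37 (2024); arXiv:2103.13379.

\bibitem{KKV} C. Kienzler, H. Koch and J. L. V\'azquez, Flatness implies smoothness for solutions of the porous medium equation, \emph{Calc. Var. Partial Differential Equations} 57 (2018).

\bibitem{KZ0} I. Kim and Y. P. Zhang, Regularity properties of degenerate diffusion equations with drifts, \emph{SIAM J. Math. Anal.} 50 (2018).

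\bibitem{KZ} I. Kim and Y. P. Zhang, Porous medium equation with a drift: free boundary regularity, \emph{Arch. Ration. Mech. Anal.} 242 (2021); arXiv:1812.08770.

\bibitem{Ko} H. Koch, \emph{Non-Euclidean singular integrals and the porous medium equation}, Habilitation thesis, Heidelberg, 1999.

\bibitem{LWZ} J. Liu, J. Wang and M. Zhou, Free boundary regularity for the porous medium equation, arXiv:2610.25740.

\bibitem{Mo} L. Monsaingeon, Numerical investigation of the free boundary regularity for a degenerate advection-diffusion problem, arXiv:1603.03352.

\bibitem{MNR} L. Monsaingeon, A. Novikov and J.-M. Roquejoffre, Traveling wave solutions of advection-diffusion equations with nonlinear diffusion, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 30 (2013).

\bibitem{Ne} M. H. A. Newman, \emph{Elements of the topology of plane sets of points}, 2nd ed., Cambridge University Press, 1951.

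\bibitem{No} A. Norton, The Zygmund Morse--Sard theorem, \emph{J. Geom. Anal.} 4 (1994).

\bibitem{V} J. L. V\'azquez, \emph{The porous medium equation: mathematical theory}, Oxford University Press, 2007.

\end{thebibliography}

\end{document}
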